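# Quadratic Expansion of Polynomials on Sets of Integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elekes conjectured that a real polynomial $F(x,y)$ which is neither additive nor multiplicative takes at least $n^{2-o(1)}$ values on every $n\times n$ grid. This was recently disproved for grids of real numbers. We prove it for grids of integers, with the optimal bound $\gg n^2$, for every polynomial in which the monomial $x^{\deg_xF}y^{\deg_yF}$ occurs. We also show that any $n$ nonzero values of an integer polynomial with at least two distinct roots have multiplicative energy $O(n^2)$. Both results are unconditional and put no restriction on the size of the integers.

## 1. Introduction

A basic question in additive combinatorics asks how small the set
$$F(A,B)=\{F(a,b):a\in A,\ b\in B\}$$
can be when $F$ is a fixed polynomial and $|A|=|B|=n$. Two kinds of polynomials behave exceptionally. We call $F\in\mathbb R[x,y]$ *additive* if $F=u(f_1(x)+f_2(y))$, and *multiplicative* if $F=u(f_1(x)f_2(y))$, for some real univariate polynomials $u,f_1,f_2$. For these one can find sets of real numbers with $|F(A,B)|=O(n)$. We refer to de Zeeuw [15] for a survey. Here we study the question when $A$ and $B$ are arbitrary sets of integers.

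### 1.1. Background

Elekes and Rónyai [5] proved that $|F(A,B)|/n\to\infty$ if $F$ is neither additive nor multiplicative. Raz, Sharir and Solymosi [10] obtained $|F(A,B)|\gg n^{4/3}$, and Solymosi and Zahl [14] raised the exponent to $3/2$. Elekes [4] conjectured the exponent $2-\varepsilon$; see [15, Section 1.2]. Pohoata [8] proved a quadratic bound when $A=B$ has a product set of size $O(n)$. Later he disproved the conjecture over the reals [9], using sets of algebraic integers. This leaves open the case of rational integers.

Over the integers, the exceptional polynomials are of interest too, since one is no longer free to make $f_1(A)$ a progression. Solymosi [13] studied superlinear growth for such polynomials over $\mathbb Q$, and asked whether it can always be strengthened to growth by a power. Assuming the Uniformity Conjecture of Caporaso, Harris and Mazur, Shkredov and Solymosi [12] showed that $(x^2+c)(y^2+c)$, with $c\neq0$, takes $\gg n^{4/3}$ values on $A\times A$.

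The multiplicative case is governed by the equation $f(a_1)f(a_2)=f(a_3)f(a_4)$. Klurman, Shkredov and Xu [7] counted its solutions in an interval. For a set $A\subset[-N,N]$, the divisor bound shows that there are at most $|A|^2N^{o(1)}$ solutions with both sides nonzero. This gives no information when $A$ is very sparse.

### 1.2. Main Results

We begin with some concrete cases.

**Theorem 1.1.** *For each of the following polynomials $F$, and all $A,B\subset\mathbb Z$ with $|A|=|B|=n$, we have $|F(A,B)|\gg_F n^2$.*

1. *Small degree: $F=x^2y+x$ or $F=x^2y^2+x+y$.*
2. *Generic polynomials: $F$ lies outside a certain proper algebraic subset of the space of real polynomials with $\deg_xF\le m$ and $\deg_yF\le d$, where $m,d\ge1$ and $(m,d)\ne(1,1)$.*
3. *Shifted powers: $F=(x^k+c)(y^k+c)$, where $k\ge2$ and $c$ is a nonzero integer.*

The first two cases come from a result about the following class.

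**Definition 1.2.** Let $m=\deg_xF$ and $d=\deg_yF$. We say that $F$ has a *dominant monomial* if $m,d\geq 1$ and the coefficient of $x^my^d$ in $F$ is nonzero.

**Theorem 1.3.** *Suppose that $F\in\mathbb R[x,y]$ has a dominant monomial and is not multiplicative. Then for all $A,B\subset\mathbb Z$ with $|A|=|B|=n$,*
$$|F(A,B)|\gg_F n^2.$$

An additive polynomial never has a dominant monomial. Thus Theorem 1.3 proves the integer case of Elekes's conjecture for this whole class, without the loss of $n^\varepsilon$.

For multiplicative polynomials we prove an energy bound. In the terminology of Rudin [11], it says that polynomial values form a $\Lambda(4)$ set in the multiplicative group $\mathbb Q_{>0}$.

**Theorem 1.4.** *Let $f\in\mathbb Q[x]$ have at least two distinct complex roots, and let $V=\{|f(a)|:a\in\mathbb Z\}\setminus\{0\}$. For every finitely supported $w:V\to[0,\infty)$,*
$$\sum_{v_1v_2=v_3v_4}w(v_1)w(v_2)w(v_3)w(v_4)\ll_f\Big(\sum_v w(v)^2\Big)^2 .$$
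*In particular, for every finite $A\subset\mathbb Z$,*
$$\#\{(a_1,a_2,a_3,a_4)\in A^4:\ f(a_1)f(a_2)=f(a_3)f(a_4)\ne0\}\ll_f|A|^2.$$

The hypothesis is necessary, because the values of $c(x+\alpha)^k$ contain an infinite geometric progression.

**Corollary 1.5.** *Let $F\in\mathbb Q[x,y]$ be nonconstant, and let $A,B\subset\mathbb Z$ with $|A|=|B|=n$.*

1. *If $F=u(f_1(x)f_2(y))$, where $f_1$ and $f_2$ each have at least two distinct roots, then $|F(A,B)|\gg_F n^2$.*
2. *If $F$ is neither additive nor of the form $u((x+\alpha)^k(y+\beta)^l)$, then $|F(A,B)|\gg_F n^{3/2}$.*

The first part replaces the conditional exponent $4/3$ of [12] by the optimal exponent $2$. The second answers the integer version of Solymosi's question for all polynomials that are not additive. The cases we do not reach are described in Remark 3.7.

### 1.3. Strategy

As in [10], we count solutions of $F(x,y)=F(x',z)$ by fixing $(x,x')$ and viewing the equation as a curve in $(y,z)$. We then bound the number of integer points on each curve individually.

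A dominant monomial keeps the roots of $F(x,\cdot)$ bounded, so the real branches of the curve stay very close to their asymptotes. We use this through the determinant method of Bombieri and Pila [3], together with the areas of lattice triangles, in the spirit of Jarník [6]. The outcome is Theorem 2.2: a component with many integer points in a window $[N,N^{1+\eta}]$ is a line or a conic of small height. If $x,x'$ are taken larger than $y,z$, we show that such components occur for only $O(n)$ pairs $(x,x')$, unless $F$ is multiplicative.

For Theorem 1.4, an elementary argument of Littlewood–Paley type reduces the problem to a single window. Theorem 2.2 then handles every $f$ except the powers of quadratics, which we treat by a congruence argument.

### 1.4. Organization of the Paper

Section 2 contains Theorem 2.2. We prove Theorem 1.3 in Section 3.1 and Theorem 1.4 in Section 3.2. Corollary 1.5 and Theorem 1.1 are deduced at the end.

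### 1.5. Notation

We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$ for a constant $C$. Implied constants may depend on $d,R$ in Section 2, and on $F$ or $f$ in Section 3. The height $H(\Gamma)$ of an integer polynomial is the largest absolute value of its coefficients. A *component* of a polynomial in $\mathbb Q[y,z]$ is an irreducible factor over $\mathbb Q$, scaled to have coprime integer coefficients.

We use three standard facts.

* (Bézout) Coprime bivariate polynomials of degrees $e,e'$ have at most $ee'$ common zeros.
* (Gelfond; see [2, Section 1.6]) A component of a nonzero integer polynomial $G$ has height $O_{\deg G}(H(G))$.
* (Schwartz–Zippel) A nonzero bivariate polynomial of degree $e$ has at most $e|A|$ zeros in $A\times A$.

## 2. A general criterion for few integer points in a window

Throughout this section, $P,Q\in\mathbb Q[t]$ have the same degree $d\ge1$ and leading coefficients $p,q$. All their complex roots have absolute value at most $R$, where $R\ge1$. Nothing is assumed about the heights of their coefficients. We first describe the curve $P(y)=Q(z)$ near infinity.

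**Lemma 2.1.** *For each $\theta\in\mathbb C$ with $\theta^d=p/q$ there is a function $Z_\theta(y)=\theta y+O_\theta(1)$, holomorphic for large $|y|$, such that*
$$Q(z)-P(y)=q\prod_\theta\,(z-Z_\theta(y)). \tag{2.1}$$
*If $|p|\ge|q|$, then $Z_\theta$ is holomorphic on $|y|>7R$ and satisfies $|Z_\theta(y)-\theta y|\le4R|\theta|$ there. In this case, every real solution of $P(y)=Q(z)$ with $|y|,|z|\ge8R$ has $z=Z_\theta(y)$ for a real $\theta$.*

*Proof.* Let $\alpha_1,\dots,\alpha_d$ be the roots of $P$. For $|y|\ge2R$ put
$$\phi_P(y)=y\prod_i(1-\alpha_i/y)^{1/d},$$
using principal branches, so that $P=p\,\phi_P^d$. As a series in $1/y$, the product is majorized by $(1-R/y)^{-1}$. Hence $|\phi_P(y)-y|\le2R$. Define $\phi_Q$ in the same way.

Let $|t|>5R$. Any solution of $\phi_Q(z)=t$ with $|z|\ge2R$ satisfies $|z-t|\le2R$. By Rouché's theorem on the circle $|z-t|=3R$, there is exactly one such solution $\chi(t)$, and it is simple. Thus $\chi$ is holomorphic.

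Put $Z_\theta(y)=\chi(\theta\phi_P(y))$. These $d$ distinct functions satisfy $Q(Z_\theta(y))=P(y)$, which gives (2.1). If $|\theta|\ge1$, they are defined for $|y|>7R$, and $|Z_\theta(y)-\theta y|\le2R+2R|\theta|\le 4R|\theta|$. Finally, $\phi_P$ and $\phi_Q$ are real on the real axis, so for a real solution we may take $\theta=\phi_Q(z)/\phi_P(y)$. ∎

By (2.1), every component $\Gamma$ of $P(y)-Q(z)$ has the form
$$\Gamma=c\prod_{\theta\in\Theta}(z-Z_\theta(y)),\qquad c\in\mathbb Z\setminus\{0\},\quad|\Theta|=\deg\Gamma. \tag{2.2}$$
We call these $Z_\theta$ the *branches* of $\Gamma$.

**Theorem 2.2.** *Let $0<\eta\le1/10$, and let $N$ be sufficiently large in terms of $d$ and $R$. Suppose that a component $\Gamma$ of $P(y)-Q(z)$ has more than $4d+8$ integer zeros with $N\le|y|,|z|\le N^{1+\eta}$. Then one of the following holds.*

1. *$\Gamma$ has degree one.*
2. *$\Gamma=c\big((z-z_0)^2-\theta^2(y-y_0)^2-\kappa\big)$ for some real $y_0,z_0,\kappa,\theta$ with $\theta^d=p/q$, and $H(\Gamma)\ll N^{19\eta}$.*

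*Proof.* The statement is symmetric in $P$ and $Q$, so assume $|p|\ge|q|$. At most two values of $\theta$ are real. By Lemma 2.1, a set $\mathcal S$ of at least $2d+5$ of the zeros satisfies $z=Z_\theta(y)$ for one real $\theta$. The $d$ values $Z_{\theta'}(y)$ are distinct for $|y|\ge N$, so $Z_\theta$ is a branch of $\Gamma$. Since $|z|\ge|\theta|(|y|-4R)$ on $\mathcal S$, we have $1\le|\theta|\ll N^\eta$.

Cauchy's estimates for $Z_\theta(y)-\theta y$ give
$$Z_\theta(y)=\theta y+\beta+\gamma/y+O(|\theta|/|y|^2),\qquad\gamma\ll|\theta|.$$
Put $\ell=z-\theta y-\beta$. On $\mathcal S$ we have
$$y\ll N^{1+\eta},\qquad\ell\ll N^{\eta-1},\qquad y\ell-\gamma\ll N^{\eta-1}. \tag{2.3}$$

Take any six points of $\mathcal S$, and form the determinant with rows $(1,y,y^2,z,yz,z^2)$. It is an integer. By column operations it equals the determinant with rows $(1,y,y^2,\ell,y\ell-\gamma,\ell^2)$, which is $O(N^{7\eta-1})$ by (2.3). Hence it is zero. It follows that a nonzero rational polynomial of degree at most two vanishes on all of $\mathcal S$. As $|\mathcal S|>2d$, Bézout's theorem shows that $\Gamma$ divides this polynomial. So $\deg\Gamma\le2$.

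Suppose that $\deg\Gamma=2$, with $\Theta=\{\theta,\theta'\}$. The quadratic part $c(z-\theta y)(z-\theta'y)$ has real coefficients, so $\theta'$ is real, and therefore $\theta'=-\theta$. Completing squares gives the form in (2). It remains to bound the height.

Choose five points $\mathbf p_0,\dots,\mathbf p_4\in\mathcal S$. No three are collinear, by Bézout's theorem. The determinant with rows $(1,y,z)$ at any three of them equals the one with rows $(1,y,\ell)$, so it is $O(N^{2\eta})$. For $\mathbf p=(y,z)$ define
$$\xi_1=\det(\mathbf p-\mathbf p_0,\ \mathbf p_1-\mathbf p_0),\qquad\xi_2=\det(\mathbf p-\mathbf p_0,\ \mathbf p_2-\mathbf p_0).$$
These are affine functions of $(y,z)$ with integer coefficients. Their Jacobian $\delta$ satisfies $0<|\delta|\ll N^{2\eta}$, and their values at the five points are $O(N^{2\eta})$.

By Cramer's rule, there is a nonzero integer polynomial $G(\xi_1,\xi_2)$, of degree at most two and height $O(N^{16\eta})$, which vanishes at the five points. Viewed in $\mathbb Z[y,z]$, it is nonzero and shares five zeros with $\Gamma$. So it equals $k\Gamma$ for a nonzero integer $k$. Comparing the discriminants of the quadratic parts, we get
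$$4k^2c^2\theta^2\ll\delta^2N^{32\eta}\ll N^{36\eta}.$$
Thus $c\theta\ll N^{18\eta}$. By (2.2) and Lemma 2.1, we have $\Gamma\ll|c|\theta^2$ for complex $y,z$ with $|y|=8R$ and $|z|=1$. Cauchy's estimates now give $H(\Gamma)\ll|c|\theta^2\ll N^{19\eta}$. ∎

## 3. Expansion on sets of integers

### 3.1. Polynomials which are not multiplicative

Let $F\in\mathbb R[x,y]$ have a dominant monomial $x^my^d$, with coefficient $a$. Let $g(x)$ be the coefficient of $y^d$ in $F$, and let $h(y)$ be the coefficient of $x^m$. Near infinity, we use the coordinates
$$X=(g(x)/a)^{1/m}=x+O(1),\qquad Y=(h(y)/a)^{1/d}=y+O(1).$$
In these coordinates $F$ has a convergent Laurent expansion
$$F=\sum_{i\le m,\ j\le d}a_{ij}X^iY^j,\qquad a_{md}=a. \tag{3.1}$$

**Lemma 3.1.** *The following are equivalent.*

1. *$F$ is multiplicative.*
2. *The polynomial $J_F=F_x\,gh'-F_y\,g'h$ is zero.*
3. *$id=jm$ whenever $a_{ij}\ne0$.*

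*Proof.* The polynomial $J_F$ is the Jacobian of $F$ and $gh$. If $F=u(f_1f_2)$, then $gh$ is a constant multiple of $(f_1f_2)^{\deg u}$, so (1) implies (2).

Since $gh=a^2X^mY^d$, the same Jacobian in the coordinates $X,Y$ is
$$a^2X^{m-1}Y^{d-1}\sum(id-jm)a_{ij}X^iY^j.$$
So (2) implies (3).

Assume (3). Put $(m_0,d_0)=(m,d)/\gcd(m,d)$ and $W=X^{m_0}Y^{d_0}$. Then $F$ is a series in descending powers of $W$. Suppose that a nonzero polynomial has such an expansion, with top term $bW^l$. Its highest power of $y$ is $y^{ld_0}$, with coefficient $bX^{lm_0}$. Hence $l\ge0$ and $X^{lm_0}\in\mathbb R[x]$. Similarly $Y^{ld_0}\in\mathbb R[y]$. We may therefore subtract $bW^l$ and repeat.

This expresses $F$ as a finite sum of terms $b_lW^l$ with $l\geq0$ and with $X^{lm_0},Y^{ld_0}$ polynomials. Let $k$ be the greatest common divisor of the exponents $l$ that occur. Then $X^{km_0}$ is a rational function, and a positive power of it is a polynomial. So it is a polynomial, and likewise $Y^{kd_0}$. As $F$ is a polynomial in their product, (1) holds. ∎

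In the next two lemmas, $F$ has integer coefficients and is not multiplicative. The first lemma rules out components of small height.

**Lemma 3.2.** *There is a constant $K=K(F)$ with the following property. Let $x,x'$ be integers with $g(x)g(x')\ne0$ and $g(x)\ne\pm g(x')$. Then every component $\Gamma\in\mathbb Z[y,z]$ of $F(x,y)-F(x',z)$ satisfies*
$$|x|\le(2H(\Gamma))^K.$$

*Proof.* Write $H=H(\Gamma)$. Call an integer polynomial *small* if it has degree $O(1)$ and height at most $(2H)^{O(1)}$.

Let $z=\psi(y)=\theta y+\cdots$ be a branch of $\Gamma$, so that $\theta^d=g(x)/g(x')$. Write this fraction as $p/q$ in lowest terms. The top homogeneous part of $\Gamma$ vanishes at $(1,\theta)$. Hence $\theta$ has absolute multiplicative Weil height $O(H)$, and $|p|,|q|\ll H^d$.

Let $s,s'$ be new variables. The polynomial $qg(s)-pg(s')$ is small and vanishes at $(x,x')$. Let $\Gamma^*(s,s')$ be a component of it which vanishes at $(x,x')$. It is small by Gelfond's inequality. By (2.2), it has positive degree in $s'$ and has a branch $s'=\varphi(s)=\lambda s+\cdots$ with $\lambda\neq0$.

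With $c$ as in (2.2), division by $\Gamma$ in the variable $z$ gives
$$c^d\big(F(s,y)-F(s',z)\big)\equiv\sum_{i\ge0}\ \sum_{0\le j<\deg\Gamma}U_{ij}(s,s')\,y^iz^j\pmod{\Gamma},$$
where the $U_{ij}$ are small. They all vanish at $(x,x')$. Suppose that $\Gamma^*$ does not divide some $U_{ij}$. Then their resultant with respect to $s'$ is a nonzero small polynomial in $s$ which vanishes at $x$. This gives the required bound.

It remains to show that $\Gamma^*$ cannot divide every $U_{ij}$. If it did, we would have
$$F(s,y)=F(\varphi(s),\psi(y))$$
for all large complex $s,y$. Letting $y\to\infty$ gives $g(s)=\theta^dg(\varphi(s))$, and letting $s\to\infty$ gives $h(y)=\lambda^mh(\psi(y))$. So $X(\varphi(s))/X(s)$ and $Y(\psi(y))/Y(y)$ are constant, and their values are $\lambda$ and $\theta$.

By (3.1), it follows that $\lambda^i\theta^j=1$ whenever $a_{ij}\ne0$. We apply this to $(m,d)$, and to a pair with $id\ne jm$ supplied by Lemma 3.1. We obtain $\theta^{jm-id}=1$. Hence $g(x)/g(x')=\theta^d$ is a rational root of unity, contrary to assumption. ∎

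Theorem 2.2 does not bound the height of a line, so lines need their own argument.

**Lemma 3.3.** *There are a constant $C$ and a nonzero polynomial $E\in\mathbb Q[s,s']$, both depending only on $F$, with the following property. Let $x,x'$ be integers with $|x|,|x'|\ge T\ge C$. If $F(x,y)-F(x',z)$ has a linear component with more than $C$ integer zeros in $[-T,T]^2$, then $E(x,x')=0$.*

*Proof.* Take $C$ to be a large integer. The line can be written as $qz=py+r$, where $p,q$ are coprime nonzero integers and $r\in\mathbb Z$. Its integer points differ by multiples of $(q,p)$, so $|p|,|q|\le2T/C$.

Let $\mu(x)$ be the mean of the roots of $F(x,\cdot)$, and let $\mu\in\mathbb Q$ be the mean of the roots of $h$. Since $F$ has a dominant monomial, $\mu(x)=\mu+O(1/|x|)$. The identity $F(x,y)=F(x',(py+r)/q)$ gives $q\mu(x')=p\mu(x)+r$. Therefore
$$r+(p-q)\mu=q(\mu(x')-\mu)-p(\mu(x)-\mu)\ll1/C.$$
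The left side belongs to the discrete group $\mathbb Z+\mathbb Z\mu$, so it vanishes when $C$ is large. The line is thus $z-\mu=\theta(y-\mu)$, with $\theta=p/q$.

Write $F=\sum_jb_j(x)(y-\mu)^j$, so that $b_d=g$. Then $b_j(x)=\theta^jb_j(x')$ for every $j$. Hence each polynomial
$$E_j(s,s')=b_j(s)^dg(s')^j-b_j(s')^dg(s)^j$$
vanishes at $(x,x')$.

Suppose that all the $E_j$ are identically zero. Then each $b_j$ is a constant multiple of $(g/a)^{j/d}$. Let $k=\gcd\{j:b_j\ne0\}$. As in Lemma 3.1, $(g/a)^{k/d}$ is a polynomial, and $F$ is a polynomial in $(g/a)^{k/d}(y-\mu)^k$. This is impossible, since $F$ is not multiplicative. So we may take $E$ to be a nonzero $E_j$. ∎

*Proof of Theorem 1.3.* We first reduce to integer coefficients. Write $F=\sum\omega_kF_k$, where $F_k\in\mathbb Q[x,y]$ and the real numbers $\omega_k$ are linearly independent over $\mathbb Q$. At an integer point, the value of $F$ determines the value of every $F_k$. Hence $|F(A,B)|\ge|G(A,B)|$ for every combination $G=\sum t_kF_k$.

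The coefficient of $x^my^d$ in $G$ and the coefficients of $J_G$ are polynomials in $(t_k)$. Neither that coefficient nor $J_G$ vanishes at $(\omega_k)$, so the same is true at some rational point. By Lemma 3.1, after scaling, we may assume $F\in\mathbb Z[x,y]$.

We may also assume that $n$ is large. The hypotheses are symmetric in the two variables, so assume that the median $T$ of the absolute values in $A$ is at least that of $B$. Then $A'=\{x\in A:|x|\ge T\}$ and $B\cap[-T,T]$ each have at least $n/2$ elements. In particular $T\gg n$. For $x\in A'$, the monic polynomial $F(x,\cdot)/g(x)$ has bounded coefficients, so its roots are bounded by some $R=R(F)$.

Let $\eta>0$ be sufficiently small in terms of $F$. The interval $[T^\eta,T]$ is covered by $O(1)$ windows $[N,N^{1+\eta}]$ with $T^\eta\le N\le T$. So there is a set $B'\subset B\cap[-T,T]$, with $|B'|\gg n$, such that one of the following holds.

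* (a) $|y|\le T^\eta$ for all $y\in B'$.
* (b) $N\le|y|\le N^{1+\eta}$ for all $y\in B'$, where $T^\eta\le N\le T$.

Call $(x,x')\in A'\times A'$ *good* if $E(x,x')\,(g(x)^2-g(x')^2)\ne0$. We claim that for a good pair, each component $\Gamma$ of $F(x,y)-F(x',z)$ has at most $\max(d^2,4d+8,C)$ zeros in $B'\times B'$.

Suppose that $\Gamma$ has more. In case (a), choose $d^2+1$ of these zeros. By Bézout's theorem, the rational polynomials of degree at most $\deg\Gamma$ vanishing at them are the scalar multiples of $\Gamma$. Cramer's rule then gives $H(\Gamma)\ll T^{O_d(\eta)}$. In case (b), Lemma 3.3 shows that $\Gamma$ is not linear, so Theorem 2.2 gives $H(\Gamma)\ll T^{19\eta}$. In both cases, as $\eta$ is small and $T$ is large,
$$(2H(\Gamma))^K<T\le|x|.$$
This contradicts Lemma 3.2 and proves the claim.

Now count the solutions of $F(x,y)=F(x',z)$ with $x,x'\in A'$ and $y,z\in B'$. Each good pair contributes $O(1)$. By the Schwartz–Zippel bound there are $O(n)$ other pairs, and each contributes at most $dn$. The total is $O(n^2)$. By the Cauchy–Schwarz inequality,
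$$|F(A,B)|\gg\frac{|A'|^2|B'|^2}{n^2}\gg n^2.\qquad∎$$

### 3.2. Products of polynomial values

For a finitely supported $w:\mathbb Q_{>0}\to[0,\infty)$, put
$$\|w\|^2=\sum_vw(v)^2,\qquad r_w(\rho)=\sum_vw(v)w(\rho v),\qquad\mathcal E(w)=\sum_\rho r_w(\rho)^2.$$
Then $\mathcal E(w)$ is the sum in Theorem 1.4. For $S\subset\mathbb Q_{>0}$, let $\Lambda(S)$ be the supremum of $\mathcal E(w)^{1/4}/\|w\|$ over nonzero $w$ supported on $S$, with $\Lambda(\emptyset)=0$.

The quantity $\mathcal E(w)^{1/4}$ is the $L^4$ norm of the Fourier transform of $w$ on the dual group of $\mathbb Q_{>0}$. Hence $\Lambda(S\cup S')\le\Lambda(S)+\Lambda(S')$. In particular, removing finitely many elements does not affect whether $\Lambda(S)$ is finite.

**Lemma 3.4.** *Let $S$ be a set of positive integers and let $\eta>0$. If $\Lambda(S\cap[M,M^{1+\eta}])$ is bounded as $M\to\infty$, then $\Lambda(S)<\infty$.*

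*Proof.* We may assume that all elements of $S$ are large. Let $S_j=S\cap[2^{2^j},2^{2^{j+1}})$. The set $S_{j-1}\cup S_j$ is covered by $O_\eta(1)$ windows, so $\Lambda(S_{j-1}\cup S_j)\le C$ for some $C$ independent of $j$. Given $w$ supported on $S$, let $w_j$ be its restriction to $S_{j-1}\cup S_j$.

At the cost of a factor $8$, we may consider only those solutions of $v_1v_2=v_3v_4$ in which $v_1$ is largest and $v_3\ge v_4$. Then $\sqrt{v_1}\le v_3\le v_1$. So if $v_1\in S_j$, then $v_3\in S_{j-1}\cup S_j$. Since $v_1/v_3=v_4/v_2$, the Cauchy–Schwarz inequality gives
$$\mathcal E(w)\le8\sum_j\sum_\rho r_{w_j}(\rho)r_w(\rho)\le8\,\mathcal E(w)^{1/2}\sum_j\mathcal E(w_j)^{1/2}\le16C^2\,\mathcal E(w)^{1/2}\|w\|^2.$$
The lemma follows. ∎

By a *representation* of $\rho$ in a set $S$, we mean an element $v\in S$ with $\rho v\in S$. We have $r_w(1)^2=\|w\|^4$. If $w$ is supported on $S$, the Cauchy–Schwarz inequality also gives
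$$\sum_{\substack{\rho\text{ with at most }k\\ \text{representations in }S}}r_w(\rho)^2\le k\sum_{\rho,v}w(v)^2w(\rho v)^2=k\|w\|^4. \tag{3.2}$$

**Lemma 3.5.** *Let $f$ and $V$ be as in Theorem 1.4, and suppose that $f$ is not a constant times a power of a quadratic. If $M$ is large, then every $\rho\ne1$ has $O(1)$ representations in $V\cap[M,M^{21/20}]$.*

*Proof.* Let $d=\deg f$. Each representation gives an integer solution of $f(z)=\pm\rho f(y)$ with $N\le|y|,|z|\le N^{11/10}$, where $N$ is a suitable constant multiple of $M^{1/d}$. We apply Theorem 2.2 with $P=\pm\rho f$ and $Q=f$. It suffices to exclude both of its alternatives. Note that $\theta^d=\pm\rho$ implies $|\theta|\ne1$.

A linear component gives an identity $f(\theta y+\beta)=\pm\rho f(y)$. Then $y\mapsto\theta y+\beta$ permutes the roots of $f$. They form a finite set of positive diameter, so $|\theta|=1$, a contradiction.

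A conic as in Theorem 2.2 is invariant under $z\mapsto2z_0-z$, so $f(2z_0-z)=f(z)$ identically. Thus $z_0$ is the mean $\mu$ of the roots of $f$, and $f(t)=u((t-\mu)^2)$ for a polynomial $u$. In the same way $y_0=\mu$. The equation of the conic now gives $u(\theta^2t+\kappa)=\pm\rho\,u(t)$. Since $|\theta|\ne1$, the polynomial $u$ has only one distinct root. So $f$ is a constant times a power of a quadratic, again a contradiction. ∎

For quadratics the curves are themselves conics, and a ratio can have many representations. The next lemma shows that the energy is still small.

**Lemma 3.6.** *Let $D$ be a nonzero integer, let $M$ be large in terms of $D$, and let*
$$S=\{t^2-D:t\in\mathbb Z\}\cap[M,M^{21/20}].$$
*Then $\mathcal E(w)\le7\|w\|^4$ for all $w$ supported on $S$.*

*Proof.* Put $L=81D^6M^{1/5}$. We first show that any three distinct representations $v_1,v_2,v_3$ of a ratio $\rho\ne1$ satisfy
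$$\gcd(v_1,v_2,v_3)\le L. \tag{3.3}$$

Write $v_i=z_i^2-D$ and $\rho v_i=y_i^2-D$, with positive integers $y_i,z_i$. For $i\ne j$,
$$(y_iz_j-y_jz_i)(y_iz_j+y_jz_i)=D(\rho-1)(v_i-v_j).$$
The right side is nonzero and has absolute value at most $|D|M^{21/20}$. The second factor on the left is at least $M$. So the integers
$$\delta_1=y_2z_3-y_3z_2,\qquad\delta_2=y_3z_1-y_1z_3,\qquad\delta_3=y_1z_2-y_2z_1$$
satisfy $0<|\delta_i|\le|D|M^{1/20}$. They also satisfy $\sum_i\delta_i(y_i,z_i)=(0,0)$.

Let $\Phi$ be the integral quadratic form defined by
$$\Phi(t_1^2,t_2^2,t_3^2)=\prod_{\pm,\pm}(t_1\pm t_2\pm t_3).$$
Then $\Phi(\delta_1^2z_1^2,\delta_2^2z_2^2,\delta_3^2z_3^2)=0$. Since $z_i^2=v_i+D$, it follows that $\gcd(v_1,v_2,v_3)$ divides $D^2\Phi(\delta_1^2,\delta_2^2,\delta_3^2)$. This integer has absolute value at most $L$, so we only need to show that it is nonzero.

If it were zero, there would be signs $\epsilon_i$ with $\sum\epsilon_i\delta_i=0$. The three points $\epsilon_i(y_i,z_i)$ would then be collinear. They are distinct, because the $\delta_i$ are nonzero. But they lie on the nondegenerate conic $y^2-\rho z^2=D(1-\rho)$, which is impossible. This proves (3.3).

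Call $\rho\ne1$ *popular* if it has at least three representations in $S$. Then $1/\rho$ is popular as well. The denominator of $\rho$ divides each of its representations, so by (3.3) a popular ratio has denominator at most $L$. Now write
$$\mathcal E(w)=\sum_{v,\rho,\sigma}w(v)\,w(\rho v)\,w(\sigma v)\,w(\rho\sigma v).$$
By (3.2), the terms in which $\rho$ is not popular, including $\rho=1$, contribute at most $3\|w\|^4$. The same holds for $\sigma$.

Consider the nonzero terms in which both ratios are popular. For given $v$ and $\rho$, at most one $\sigma$ occurs. Indeed, two values $\sigma,\sigma'$ would give three distinct representations $v,\sigma v,\sigma'v$ of $\rho$, with
$$\gcd(v,\sigma v,\sigma'v)\ge M/L^2>L,$$
contrary to (3.3). So each such term is determined by the pair $(v,\rho v)$. Using $1/\sigma$ in place of $\sigma$, we see that it is also determined by $(\sigma v,\rho\sigma v)$. The term is at most
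$$\tfrac12w(v)^2w(\rho v)^2+\tfrac12w(\sigma v)^2w(\rho\sigma v)^2,$$
so these terms contribute at most $\|w\|^4$ in total. ∎

**Remark 3.7.** Some hypothesis like that of Theorem 1.3 is needed for the exact order $n^2$. The polynomial $x^2+xy+y^2$ is neither additive nor multiplicative, yet it takes only $O(n^2/\sqrt{\log n})$ values on $\{1,\dots,n\}^2$; see [15]. Here the roots of $F(x,\cdot)$ are as large as $x$, so Theorem 2.2 does not apply. We do not prove Elekes's bound $n^{2-\varepsilon}$ for polynomials without a dominant monomial. Nor do we treat additive polynomials such as $x^2+y^2$, or sets of rational numbers.

We now complete the proofs of the remaining results.

*Proof of Theorem 1.4.* We must show that $\Lambda(V)<\infty$. After scaling, assume $f\in\mathbb Z[x]$. If $f$ is not a constant times a power of a quadratic, this follows from Lemma 3.5, (3.2) and Lemma 3.4.

Otherwise, the monic quadratic has rational coefficients and distinct roots. Completing the square gives $|f(t)|=c\,|(\alpha t+\beta)^2-D|^k$, where $c>0$ is rational and $\alpha,\beta,D$ are integers with $\alpha D\ne0$. The map $v\mapsto cv^k$ is injective on $\mathbb Q_{>0}$ and preserves the equation $v_1v_2=v_3v_4$ in both directions. So it suffices to treat the set of positive integers of the form $t^2-D$. This is done by Lemmas 3.6 and 3.4.

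For the last assertion, take $w(v)=\#\{a\in A:|f(a)|=v\}$. Then $w\le2\deg f$, so $\|w\|^2\ll|A|$. ∎

*Proof of Corollary 1.5.* Suppose first that $F=u(f_1(x)f_2(y))$, with $u,f_1,f_2$ nonconstant. We may take $f_1,f_2$ monic. The leading coefficient of $F$ in $y$ is a constant multiple of $f_1^{\deg u}$, so $f_1\in\mathbb Q[x]$. Similarly $f_2\in\mathbb Q[y]$.

Let $S_1$ and $S_2$ be the sets of nonzero values of $|f_1|$ on $A$ and of $|f_2|$ on $B$. For large $n$ both have size $\gg n$, and $|F(A,B)|\gg|S_1S_2|$. Two applications of the Cauchy–Schwarz inequality give
$$|S_1S_2|\ge\frac{|S_1|^2|S_2|^2}{\mathcal E(1_{S_1})^{1/2}\,\mathcal E(1_{S_2})^{1/2}}.$$
We always have $\mathcal E(1_{S_i})\le n^3$. If $f_i$ has two distinct roots, Theorem 1.4 gives $\mathcal E(1_{S_i})\ll n^2$. This proves (1), and it proves (2) when $F$ is multiplicative.

The rest of (2) is the theorem of Solymosi and Zahl [14]: if $F\in\mathbb R[x,y]$ is neither additive nor multiplicative, then $|F(A,B)|\gg_Fn^{3/2}$ for all $A,B\subset\mathbb R$ of size $n$. ∎

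*Proof of Theorem 1.1.* Case (1): We have $J_F=x^2$ and $J_F=2xy(x-y)$ respectively. Apply Lemma 3.1 and Theorem 1.3.

Case (2): By the same results, the bound holds outside the algebraic set on which the coefficient of $x^my^d$ or the polynomial $J_F$ vanishes. To see that this set is proper, assume by symmetry that $m\ge2$. Then $F=x^my^d+x$ has $J_F=dx^my^{d-1}\ne0$.

Case (3): This is an instance of Corollary 1.5(1). ∎
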